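\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\widetilde{\Omega}}
\newcommand{\mc}[1]{\mathcal{#1}}

\title{Roots of Hermite--Pad\'e polynomials of functions with branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hermite--Pad\'e polynomials, of both types, of an arbitrary independent system of multivalued analytic functions whose singularities have capacity zero. We prove that their roots have a limiting distribution along every ray of multi-indices, which extends Stahl's theorem from one function to several. If the singular set is finite, the distribution is given by an abelian integral with imaginary periods on a compact Riemann surface. This is the $n$-th root form of a conjecture of Nuttall.
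\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f_1,\dots,f_m$ be holomorphic at infinity, let $n_1,\dots,n_m$ be positive integers and put $n=n_1+\dots+n_m$. The Hermite--Pad\'e polynomials of types I and II are the non-zero polynomial vectors $Q=(Q_0,\dots,Q_m)$ and $P=(P_0,\dots,P_m)$ such that, for $1\le j\le m$ and as $z\to\infty$,
\begin{align}
\deg Q_j&\le n_j-1, & Q_0+Q_1f_1+\dots+Q_mf_m&=O(z^{-n}),\label{eq:I}\\
\deg P_0&\le n, & P_j-f_jP_0&=O(z^{-n_j-1}).\label{eq:II}
\end{align}
We ask where their roots go as $n\to\infty$, when the $f_j$ are algebraic functions or, more generally, functions with branch points.

For $m=1$ these are the Pad\'e polynomials, and Stahl's theorem \cite{stahl} gives the answer: the roots follow the equilibrium measure of the cut of least capacity which makes $f_1$ single-valued. For $m\geq2$, Nuttall \cite{nuttall} conjectured in 1984 that the asymptotics are governed by an abelian integral on some $(m+1)$-sheeted Riemann surface. Outside special classes of functions, it has remained open whether such a surface exists, and even whether the roots have a limiting distribution.

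Our starting point is the method by which Masoero and Roffelsen \cite{maro} located the roots of the generalised Hermite polynomials. They characterise the roots by an inverse monodromy problem with a large parameter, and express that problem as a set of relations among subdominant solutions. The WKB approximation turns these relations into conditions on a Boutroux curve, that is, a curve with a differential whose periods are imaginary. A rigidity theorem for such curves then determines the roots.

Problems \eqref{eq:I} and \eqref{eq:II} are inverse monodromy problems too: they ask for functions with a prescribed law of analytic continuation and with large prescribed exponents at infinity. The obstacle is that, for general $f_j$, there is no differential equation with boundedly many accessory parameters to which the WKB method could be applied. We therefore keep only the exponential growth rates of the solutions and the flags of subdominant solutions. We show by potential theory that these have the WKB form, and that they are rigid. The outcome is as follows.
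\begin{enumerate}
\item For every independent system in Stahl's class, and along every ray $n_j/n\to\theta_j>0$, the polynomials and all branches of the remainders have $n$-th root asymptotics. The roots have limiting distributions, and the approximants $P_j/P_0$ converge in capacity to $f_j$ in a domain around infinity.
\item If there are finitely many singular points, all these limits are described by an irreducible $(m+1)$-sheeted Boutroux curve.
\end{enumerate}
No assumption is made on the position or the nature of the singularities. We do not address strong asymptotics, which Nuttall's conjectures also cover.

Section \ref{sec:results} contains the precise statements and an explicit example. Section \ref{sec:curve} proves rigidity and constructs the curve. Section \ref{sec:wkb} proves the local theorem which takes the place of the WKB approximation, and Section \ref{sec:proof} deduces the asymptotics. The linear algebra that we use is gathered in the appendix.

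\subsection*{Note on the Literature}
The link between Hermite--Pad\'e approximation and monodromy problems is classical, see \cite{chud,nuttall}. For Markov functions with real supports, root distributions were obtained from vector equilibrium problems in \cite{gr,grs}. For complex branch points, the closest results known to us treat pairs of functions with two branch points each in the genus zero case \cite{akv}, complex Angelesco systems \cite{rakh}, and $m$ functions which are meromorphic on a given $(m+1)$-sheeted surface \cite{nuttall,kpsc}. In the last case the surface is part of the data. For semiclassical functions a differential equation is available, and a model case was solved by the WKB method in \cite{mrs}. To the best of our knowledge, no general theorem was previously proved for any $m\ge2$.

Several of our tools have earlier sources. In dimension two, Theorem \ref{thm:det} is the lemma behind the potential-theoretic proof of the second main theorem by Eremenko and Sodin \cite{es}, see also \cite{efs}. The blow-up in Lemma \ref{lem:sides} is of the kind used by Tolsa and Volberg \cite{tv} for triple points of harmonic measure, and its conclusion is modelled on \cite{bhp}. Our flat families may be viewed as harmonic maps into a Euclidean building in the sense of Gromov and Schoen \cite{gs}, which suggested Lemma \ref{lem:compare}. Such maps were related to WKB problems in \cite{knps}. The proofs below rely only on standard facts about subharmonic and Sobolev functions \cite{eg,horm,rans}.

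\section{Results}\label{sec:results}

Let $A\subset\C$ be a compact set of zero logarithmic capacity, let $\Omega=\C\setminus A$, and put $d=m+1$. Fix $R>1$ such that $A\subset\{|z|<R\}$ and the $f_j$ are holomorphic on $\{R\le|z|\le\infty\}$. We assume throughout that
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} each $f_j$ continues meromorphically along every path in $\Omega$;
\item\label{H2} $1,f_1,\dots,f_m$ are linearly independent over the field of single-valued meromorphic functions on $\Omega$.
\end{enumerate}
For $m=1$, condition \ref{H2} says that $f_1$ is multivalued.

Let $\Om$ be the universal cover of $\Omega$, with deck group $\Gamma$, and fix a component $\mc{E}$ of the preimage of $\{|z|>R\}$. Continuation from $\mc E$ makes $F=(1,f_1,\dots,f_m)$ a meromorphic vector on $\Om$. Let $K$ be the field generated over $\Q$ by the entries of the branches $F\circ\gamma$, $\gamma\in\Gamma$. It is countable. We set $V=K^d$, with standard basis $e_0,\dots,e_m$, and identify $V$ with its dual by the dot product. The group $\Gamma$ acts semilinearly on $V$.

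\begin{lem}\label{lem:span}
Condition \ref{H2} holds if and only if the branches $F\circ\gamma$ span $V$. If the $f_j$ are algebraic, or solve Fuchsian equations with rational coefficients, and $A$ is the set of finite singular points, then \ref{H2} is equivalent to linear independence over $\C(z)$.
\end{lem}
\begin{proof}
A single-valued relation holds for all branches, so it prevents them from spanning. Conversely, the annihilator of the branches is $\Gamma$-invariant. Its reduced echelon basis is unique, hence single-valued.

In the Fuchsian case, which includes the algebraic one, an entry of this basis is a single-valued quotient $g/h$ of polynomials in the branches. At a point of $A\cup\{\infty\}$, apply to $g$ and $h$ a polynomial in the local monodromy which sends $h$ to a non-zero eigenvector. The quotient is unchanged, and both of its terms become the same power of the local coordinate times a meromorphic function. Hence $g/h$ is rational.
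\end{proof}

We fix $\theta_1,\dots,\theta_m>0$ with sum $1$ and put
\[
\theta_0=-1,\qquad v_0=F,\qquad v_j=e_j\quad(1\le j\le m).
\]
The $v_j$ form a basis of $V$. The numbers $\theta_0,\dots,\theta_m$ add up to zero, and
\begin{equation}\label{eq:subsums}
\sum_{j\in J}\theta_j\neq0\quad\text{if }\emptyset\ne J\subsetneq\{0,\dots,m\}.
\end{equation}

\subsection{The Equilibrium Norm}
In the next two definitions, $V$ may be any space of finite dimension $d$ over a countable field.

\begin{defi}
A norm on $V$ is a function $w:V\setminus\{0\}\to\R$, extended by $w(0)=-\infty$, such that $w(cv)=w(v)$ for scalars $c\neq0$ and $w(v+v')\le\max\{w(v),w(v')\}$. A basis $(b_i)$ is adapted to $w$ if
\[
w\Big(\sum c_ib_i\Big)=\max_{c_i\ne0}w(b_i).
\]
The values $\la_1\le\dots\le\la_d$ of $w$ on an adapted basis are its exponents. For a subspace $W$, we denote by $w_W$ the sum of the exponents of $w|_W$. The dual norm is $w^*(\xi)=\max\{-w(v):\xi\cdot v\ne0\}$.
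\end{defi}

For a family of norms depending on a point, we write $w_v$ for the value at $v$, regarded as a function of the point.

\begin{defi}
A family of norms on a Riemann surface is flat if $w_W$ is subharmonic for every subspace $W$, and $w_V$ is harmonic.
\end{defi}

The model is a linear differential equation with a basis of solutions of size $|\exp(n\int y_i\,dz)|$. There $w_v$ is the growth rate of the solution $v$, the sublevel sets of $w$ are the spaces of subdominant solutions, and $w_V$ is the growth rate of the Wronskian.

\begin{defi}\label{def:eq}
An equilibrium norm is a flat family $w$ of norms on $V=K^d$, parametrised by $\Om$, such that
\begin{enumerate}[label=(\roman*)]
\item $w_V=0$ and $w_{v\circ\gamma}=w_v\circ\gamma$ for $\gamma\in\Gamma$, so that the exponents are functions on $\Omega$;
\item $\la_d$ is bounded above on bounded subsets of $\Omega$;
\item $w_{v_j}\le\theta_j\log|z|+C$ on $\mc E$, for $0\le j\le m$ and some constant $C$.
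\end{enumerate}
\end{defi}

Let $\theta_{(1)}\le\dots\le\theta_{(d)}$ be the $\theta_j$ in increasing order. By \ref{A5} in the appendix, an equilibrium norm satisfies
\begin{equation}\label{eq:infty}
w_v=\max_{c_j\neq0}\theta_j\,\log|z|+O(1),\qquad \la_i=\theta_{(i)}\log|z|+O(1)
\end{equation}
on $\mc E$, uniformly in $v=\sum c_jv_j\neq0$.

\begin{thm}\label{thm:eq}
There is exactly one equilibrium norm. The functions $w_v$ and $\la_i$ are continuous.
\end{thm}

\begin{thm}\label{thm:curve}
Let $A$ be finite. There is an irreducible polynomial $\chi(z,y)\in\C(z)[y]$, monic of degree $d$, whose compact Riemann surface $\mc R$ has the following properties.
\begin{enumerate}
\item The differential $y\,dz$ is holomorphic above $\C$, and the $d$ values of $zy$ tend to $\theta_0,\dots,\theta_m$ as $z\to\infty$.
\item $\mc R$ is a Boutroux curve: all periods of $y\,dz$ are imaginary.
\item For a suitable constant of integration, the values of $\la=\Re\int y\,dz$ above $z\in\Omega$ are the exponents $\la_1(z),\dots,\la_d(z)$ of the equilibrium norm.
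\end{enumerate}
The Stokes complex $\mc C=A\cup\bigcup_i\{\la_i=\la_{i+1}\}$ is a finite union of analytic arcs and points.
\end{thm}

Ordering the sheets of $\mc R$ by the value of $\la$ gives what is known as the Nuttall partition.

\subsection{Root Asymptotics}
Take any sequence of multi-indices with $n\to\infty$ and $n_j/n\to\theta_j$. For each of them take any solutions $Q,P$ of \eqref{eq:I} and \eqref{eq:II}; these need not be unique. Let $w$ be the equilibrium norm.

\begin{thm}\label{thm:asymp}
After multiplying each $Q$ and $P$ by a suitable constant, for every non-zero $v\in V$ we have
\[
\frac1n\log|Q\cdot v|\to w_v,\qquad \frac1n\log|P\cdot v|\to w^*_v\qquad\text{in }L^1_{loc}(\Om).
\]
\end{thm}

The choices $v=F\circ\gamma$ and $v=e_j-(f_j\circ\gamma)e_0$ give the branches of the remainders. The choice $v=e_j$ gives our main result.

\begin{thm}\label{thm:roots}
For $0\le j\le m$, the functions $w_{e_j}$ and $w^*_{e_j}$ extend subharmonically to $\C$. Counting roots with multiplicity, we have the weak limits
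\[
\frac1n\sum_{Q_j(x)=0}\delta_x\to\frac{1}{2\pi}\Delta w_{e_j},\qquad
\frac1n\sum_{P_j(x)=0}\delta_x\to\frac{1}{2\pi}\Delta w^*_{e_j}.
\]
The first limit has mass $\theta_j$ if $j\geq1$ and mass $\max_k\theta_k$ if $j=0$. The second has mass $1$. If $A$ is finite, both are carried by $\mc C$. On each arc they are either zero or equal to $\frac1{2\pi}|y_+-y_-||dz|$, where $y_\pm$ are two roots of $\chi$.
\end{thm}
\begin{proof}
The functions are $\Gamma$-invariant and bounded near the polar set $A$, so they extend. By Theorem \ref{thm:asymp} and the maximum principle, the functions $\frac1n\log|Q_j|$ are locally uniformly bounded above on $\C$, and hence converge in $L^1_{loc}(\C)$. Their Laplacians converge too. The mass of the limit is read off from \eqref{eq:infty}. It matches the bound on $\deg Q_j$, so no mass escapes to infinity. The argument for $P_j$ is the same.

If $A$ is finite, then on each component of $\C\setminus\mc C$ the continuous function $w_{e_j}$, or $-w^*_{e_j}$, is one branch of $\la$. The density is given by the jump of the normal derivative. There are no atoms, since the functions are locally bounded.
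\end{proof}

\begin{cor}
Let $D$ be the component of $\{z\in\Omega:\la_1<\la_2\}$ which contains all large $z$. The $f_j$ extend to single-valued meromorphic functions on $D$. For every compact $E\subset D$ and every $\e>0$,
\[
\operatorname{cap}\left\{z\in E:\ |f_j-P_j/P_0|^{1/n}>e^{\la_1-\la_2+\e}\right\}\to0 .
\]
\end{cor}
\begin{proof}
By Lemma \ref{lem:local} below, $\la_1$ is harmonic on $D$, and the line on which $w=\la_1$ is constant on each connected lift of $D$. On the lift which contains the far part of $\mc E$, this line is $KF$ by \eqref{eq:infty}. A deck transformation preserving that lift therefore preserves $KF$, and so fixes $F$. Moreover $w^*_{e_0}=-\la_1$ and $w^*_{e_j-f_je_0}\le-\la_2$ there.

Let $B\Subset D$ be an open neighbourhood of $E$. Let $p$ and $q$ be the monic polynomials whose roots are, respectively, the roots of $P_0$ and the poles of $f_j$ in $B$. By Theorem \ref{thm:roots}, $\deg p=o(n)$. Hence the harmonic functions $\frac1n\log|P_0/p|$ tend to $-\la_1$ in $L^1(B)$, and so uniformly on $E$. By Hartogs' lemma, $\frac1n\log|q(P_j-f_jP_0)|\le-\la_2+o(1)$ on $E$. For large $n$, the set in question thus lies in $\{|pq|\le e^{-\e n/2}\}$, which is empty or has capacity $e^{-\e n/(2\deg pq)}$.
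\end{proof}

Because of uniqueness, any norm which satisfies Definition \ref{def:eq} gives the asymptotics. For two branch points this yields a law which does not depend on the functions. For $0<\phi<\pi$ with $d\phi\in\pi\mathbb Z$, let $\rho_\phi$ be the probability measure on the real $x$-axis given by
\[
d\rho_\phi=\frac{\sin\phi}{\pi-\phi}\,\frac{dr}{r^2-2r\cos\phi+1},\qquad \frac{x+1}{x-1}=(re^{i\phi})^d,\quad r>0 .
\]

\begin{cor}\label{cor:two}
Let $A=\{-1,1\}$ and $\theta_1=\dots=\theta_m=1/m$. Suppose that the $f_j$ continue meromorphically along all paths in $\overline\C\setminus A$. Then the normalised counting measures of the roots of each $P_j$ tend to $\rho_{\pi/d}$, and those of each $Q_j$ tend to $\rho_{\pi-\pi/d}$.
\end{cor}
\begin{proof}
The vector $F$ is a meromorphic function of $t=\log\frac{z+1}{z-1}\in\C$, where $t\to0$ as $z\to\infty$ in $\mc E$. Its branches are $F_k=F(t+2\pi ik)$. Any $d$ consecutive branches form a basis, since a shortest relation among consecutive branches would otherwise confine all of them to a proper subspace. Put
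\[
h_k=\tfrac dm\log|e^{(t+2\pi ik)/d}-1|-\tfrac1m\log|e^t-1|.
\]
Let $w$ be the norm for which the $F_k$ with $-\pi d<\Im t+2\pi k\le\pi d$ form an adapted basis, with values $h_k$. For fixed $t$, these values increase with $|\Im t+2\pi k|$, and their sum is zero.

Where the basis changes, $F_k$ is exchanged with $F_{k-d}$, and $h_k=h_{k-d}$ is the largest value. The two bases thus define the same norm nearby. So each $w_v$ is locally a maximum of harmonic functions, and $w$ is flat by Theorem \ref{thm:det} below. Conditions (i)--(iii) of Definition \ref{def:eq} follow from the formula for $h_k$.

Since $e_j\cdot F_k\ne0$, we have $w^*_{e_j}=-\la_1$. The vector $e_j$ is not a combination of $d-1$ consecutive branches, for shifting the combination would give a relation among $d$ of them. So $w_{e_j}=\la_d$. The two smallest values coincide when the corresponding numbers $e^{(t+2\pi ik)/d}$ are $re^{\pm i\phi}$ with $\phi=\pi/d$. The two largest coincide when the same holds with $\phi=\pi-\pi/d$. In each case the Laplacian is a constant multiple of $|d\arg(re^{i\phi}-1)|$, hence of $\rho_\phi$.
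\end{proof}

The limit for $Q_j$ is supported on $[-1,1]$ when $m$ is odd, and on $\R\setminus(-1,1)$ when $m$ is even. For $m=1$ it is the arcsine law. For $m=2$ it is the law found in \cite{mrs} for the pair $f,f^2$, with $f$ a power of $(z-1)/(z+1)$.

\section{The Boutroux Curve}\label{sec:curve}

Here we prove Theorems \ref{thm:eq} and \ref{thm:curve}, apart from the existence of the equilibrium norm, which is obtained in Section \ref{sec:proof}. There are five steps.
\begin{enumerate}[label=S.\arabic*]
\item\label{s1} A flat family is continuous, and its subdominant spaces persist locally.
\item\label{s2} The distance between two flat families is subharmonic.
\item\label{s3} There is at most one equilibrium norm.
\item\label{s4} The derivatives of the exponents solve a polynomial equation with holomorphic coefficients.
\item\label{s5} For finite $A$, this equation defines an irreducible Boutroux curve.
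\end{enumerate}
We write $M_k=\la_{d-k+1}+\dots+\la_d$ and $s_k=\la_1+\dots+\la_k=w_V-M_{d-k}$, with $M_0=s_0=0$. For a flat family, $M_k$ is subharmonic by \ref{A4}, and so $s_k$ is superharmonic.

\subsubsection*{Step \ref{s1}}
\begin{lem}\label{lem:local}
Let $w$ be flat on a plane domain. Then the $\la_i$ and the $w_v$ are continuous. If $W$ is a sublevel set of $w(z_0)$, then for $z$ near $z_0$ it is a sublevel set of $w(z)$, and $w_W$ is harmonic near $z_0$.
\end{lem}
\begin{proof}
Let $k=\dim W$. We may assume $0<k<d$, so that $g=\la_{k+1}(z_0)-\la_k(z_0)>0$. The function $h=w_W-s_k\geq0$ is subharmonic and vanishes at $z_0$. Hence $h<g/2$ near $z_0$.

Put $M=\sum_jM_j$. The open set $\{M<M(z_0)-\e\}$ is thin at $z_0$, so it misses arbitrarily small circles centred at $z_0$ \cite[\S5.4]{rans}. The $M_j$ are upper semicontinuous, so on a small such circle each of them is within $d\e$ of its value at $z_0$. For small $\e$ this gives $\la_{k+1}-\la_k>g/2>h$ on the circle. By \ref{A3}, $h=0$ on the circle, and hence inside it. Therefore $w_W=s_k$ is harmonic near $z_0$.

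Now let $\la_{a+1}=\dots=\la_b$ be a maximal block of equal exponents at $z_0$. We have shown that $s_a$ and $s_b$ are harmonic near $z_0$. Thus $\la_b=s_b-s_{b-1}$ is upper semicontinuous there, and $\la_{a+1}=s_{a+1}-s_a$ is lower semicontinuous. So all exponents in the block are continuous at $z_0$. The gaps therefore persist, and $h=0$ shows by \ref{A3} that $W$ remains a sublevel set. Finally, each $w_v$ stays in one block near $z_0$, so it is continuous.
\end{proof}

\subsubsection*{Step \ref{s2}}
Two norms $w,w'$ have a common adapted basis $(b_i)$, and the multiset of pairs $(w(b_i),w'(b_i))$ does not depend on it, by \ref{A1}. Let $\kappa_1\ge\dots\ge\kappa_d$ be the differences $w(b_i)-w'(b_i)$, and put $D_k(w,w')=\kappa_1+\dots+\kappa_k$.

\begin{lem}\label{lem:compare}
Let $w,w'$ be flat on a connected Riemann surface.
\begin{enumerate}
\item The functions $D_k(w,w')$ are continuous and subharmonic.
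\item Suppose that $\kappa_1$ is a constant $c$. Then the number of $b_i$ with $w(b_i)-w'(b_i)=c$ is constant, and the sum of $w(b_i)$ over these $b_i$ is harmonic.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $z_0$. Let $\sigma_1<\sigma_2<\cdots$ be the values of $w(z_0)$, with sublevel sets $W_1\subset W_2\subset\cdots$, and put $W_0=0$. Define $\sigma'_j$ and $W'_j$ likewise for $w'$.

For $z$ near $z_0$, take a common adapted basis of $w(z)$ and $w'(z)$. By Lemma \ref{lem:local}, each $W_i$ and each $W'_j$ is spanned by a part of it. Give a basis vector $b$ the label $(i,j)$ if $b\in W_i\setminus W_{i-1}$ and $b\in W'_j\setminus W'_{j-1}$. The number of vectors with a given label does not depend on $z$, and their pairs of values tend to $(\sigma_i,\sigma'_j)$ as $z\to z_0$. In particular the $\kappa_i$ are continuous.

Suppose that $k=d$ or $\kappa_k(z_0)>\kappa_{k+1}(z_0)$. Exactly $k$ basis vectors have a label with $\sigma_i-\sigma'_j\ge\kappa_k(z_0)$. Let $\alpha$ and $\alpha'$ be the sums of $w$ and $w'$ over them, so that $D_k=\alpha-\alpha'$ near $z_0$. For fixed $i$ the selected labels are those with $j\le J(i)$, and for fixed $j$ they are those with $i>I(j)$, for suitable $I(j),J(i)\geq 0$. Hence
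\[
\alpha=\sum_i\Big(w_{W_{i-1}+(W_i\cap W'_{J(i)})}-w_{W_{i-1}}\Big),\qquad
\alpha'=\sum_j\Big(w'_{W'_j}-w'_{W'_{j-1}+(W'_j\cap W_{I(j)})}\Big).
\]
By Lemma \ref{lem:local}, $\alpha$ is subharmonic and $\alpha'$ is superharmonic near $z_0$. So $D_k$ is subharmonic there.

Any other $k$ lies between two consecutive indices $k_1<k_2$ of this kind, where we allow $k_1=0$ and $D_0=0$. By concavity in $k$, the function $D_k$ dominates the corresponding convex combination of $D_{k_1}$ and $D_{k_2}$, with equality at $z_0$. So $D_k$ has the sub-mean property on small circles about $z_0$. This proves (1).

For (2), let $k$ be the multiplicity of $c$ at $z_0$. Then $D_k\le kc$, with equality at $z_0$, so $D_k=kc$ near $z_0$. Also $\kappa_{k+1}<c$ nearby if $k<d$. Thus the multiplicity is locally constant, and $\alpha=\alpha'+kc$ is both subharmonic and superharmonic.
\end{proof}

\subsubsection*{Step \ref{s3}}
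\begin{proof}[Proof of uniqueness in Theorem \ref{thm:eq}]
Let $w,w'$ be equilibrium norms. The subharmonic function $D_1(w,w')$ descends to $\Omega$. It is bounded on bounded sets, because $-(d-1)\la_d\le w_v\le\la_d$ and likewise for $w'$. It is bounded near infinity by \eqref{eq:infty}. So it extends across $A$ to a bounded subharmonic function on $\C$, and is a constant $c$.

Let $k$ and $\alpha$ be the number and the sum in Lemma \ref{lem:compare}(2). The function $\alpha$ descends to $\Omega$ and is bounded near $A$, so it extends harmonically to $\C$. At each point it is a sum of $k$ of the exponents of $w$. If $k<d$, then \eqref{eq:subsums} and \eqref{eq:infty} give $|\alpha|\to\infty$ as $z\to\infty$, which contradicts the maximum principle. So $k=d$ and $w=w'+c$. Since $w_V=w'_V$, we have $c=0$.
\end{proof}

\subsubsection*{Step \ref{s4}}
Let $\mc W=W^{1,1}_{loc}\cap L^\infty_{loc}$. This is an algebra, and it contains the locally bounded subharmonic functions. We use repeatedly that two $W^{1,1}_{loc}$ functions have the same gradient almost everywhere on the set where they agree. We write $\partial=\partial/\partial z$.

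\begin{lem}\label{lem:holo}
Let $w$ be flat on a plane domain.
\begin{enumerate}
\item For every polynomial $p$ in three variables, $\sum_ip(\la_i,\nabla\la_i)\in\mc W$.
\item The functions $p_k=\sum_i(\partial\la_i)^k$, $k\geq1$, agree almost everywhere with holomorphic functions.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $\zeta\in\C=\R^2$ and $\eta\in\R$. For small $h>0$, the family $w^h(z)=(1+\eta h)\,w(z+h\zeta)$ is flat. At each point $w_v$ equals one of the $\la_i$, so $|\nabla w_v|\le G:=\max_i|\nabla\la_i|\in L^1_{loc}$ almost everywhere. As $V$ is countable, for almost every $z$ we have
\[
\frac1h\sup_{v\neq0}|w^h_v(z)-w_v(z)|\le|\zeta|\int_0^1G(z+sh\zeta)\,ds+|\eta|\max_i|\la_i(z+h\zeta)| .
\]
The subharmonic functions $h^{-1}D_k(w^h,w)$ are therefore bounded in $L^1_{loc}$, and hence locally uniformly bounded above. They are also locally uniformly bounded below, since $D_k\ge\frac kdD_d$ and $D_d$ is harmonic.

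By Lemma \ref{lem:local}, for fixed $z$ and small $h$, an increasingly ordered adapted basis of $w(z+h\zeta)$ is also one of $w(z)$. So the differences $\kappa$ are the numbers $(1+\eta h)\la_i(z+h\zeta)-\la_i(z)$. As $h\to0$, the function $h^{-1}D_k$ thus tends almost everywhere to the sum $S_k$ of the $k$ largest of the numbers $\zeta\cdot\nabla\la_i+\eta\la_i$. By dominated convergence, $S_k$ agrees almost everywhere with a locally bounded subharmonic function. Consequently
\[
\sum_i(\zeta\cdot\nabla\la_i+\eta\la_i)^l=\sum_k(S_k-S_{k-1})^l\in\mc W
\]
for all $l$. Powers of linear forms span the polynomials, which gives (1).

(2) We use induction on $d$. Subtracting a harmonic function from $w$ shifts all $\partial\la_i$ by one holomorphic function, so we may assume $w_V=0$.

Near a point where $\la_1<\la_d$, Lemma \ref{lem:local} provides a fixed sublevel set $W\neq0,V$ with $w_W$ harmonic. The restriction of $w$ to $W$ is flat. So is the family on $V/W$ given by $w_v$, $v\notin W$, because its sum of exponents on $U/W$ is $w_U-w_W$. The exponents of $w$ are those of the two families together. By induction, $\bar\partial p_k=0$ on the open set $\{\la_1<\la_d\}$.

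On the complementary set all $\la_i$ vanish. There $p_k=0$ almost everywhere, and so $\nabla p_k=0$ almost everywhere by (1). Thus $p_k\in W^{1,1}_{loc}$ satisfies $\bar\partial p_k=0$, and Weyl's lemma applies.
\end{proof}

\subsubsection*{Step \ref{s5}}
\begin{proof}[Proof of Theorem \ref{thm:curve}]
By Lemma \ref{lem:holo}(2), the polynomial
\[
\chi(z,y)=\prod_i\big(y-2\partial\la_i(z)\big)=y^d+a_1(z)y^{d-1}+\dots+a_d(z)
\]
has holomorphic coefficients on $\Omega$.

Near $a\in A$ the $M_k$ extend to bounded subharmonic functions, so $\nabla\la_i$ is square integrable. The subharmonic function $|a_k|^{2/k}$ is then integrable near $a$. The sub-mean inequality on discs of radius $|z-a|/2$ gives $a_k=o(|z-a|^{-k})$. So $a_k$ is meromorphic at $a$, and $(z-a)y\to0$ for every root $y$. Hence $y\,dz$ is holomorphic above $a$.

At infinity, $M_k$ differs from a multiple of $\log|z|$ by a bounded subharmonic function, by \eqref{eq:infty}. Therefore $2\partial\la_i=\theta_{(i)}/z+g_i$, with $g_i$ square integrable near infinity. The mean of $|zg_i|^2$ over $\{r<|z|<4r\}$ then tends to zero. By the sub-mean inequality, $z^ka_k$ is bounded, so it has a limit at infinity. Evaluating this limit along points where all $zg_i\to0$, we find that the values of $zy$ tend to $\theta_0,\dots,\theta_m$. In particular the $a_k$ are rational.

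Consider a monic factor of $\chi$ over $\C(z)$ of positive degree. The sum of its roots is a rational function without finite poles which vanishes at infinity, so it is zero. The corresponding $\theta_j$ then add up to zero, and \eqref{eq:subsums} shows that the factor is $\chi$. This proves irreducibility and (1).

Take a disc in $\Omega$ on which the roots $y_1,\dots,y_d$ are distinct and holomorphic. For almost every $z$ there is a unique index $i=i(j,z)$ with $2\partial\la_i=y_j$, and we put $h_j(z)=\la_{i(j,z)}(z)$. By Lemma \ref{lem:holo}(1), $\sum_jh_jy_j^k\in\mc W$ for $0\le k<d$. Inverting the Vandermonde matrix gives $h_j\in\mc W$. On the set $\{i(j,z)=i\}$ we have $h_j=\la_i$, so $2\partial h_j=y_j$ almost everywhere. Thus $h_j$ has a harmonic representative. By continuity, the $h_j$ are the $\la_i$ up to order at every point of the disc.

The $h_j$ patch to a single-valued function $\la$ on $\mc R$ minus a finite set, with $d\la=\Re(y\,dz)$. This gives (2) and (3).

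Finally, on each non-diagonal component of the normalisation of $\mc R\times_{\overline\C}\mc R$, the function $\la(p)-\la(p')$ is harmonic up to finitely many logarithmic poles. It is not constant, since $y(p)\not\equiv y(p')$. Its zero set is therefore a finite graph with analytic edges. Up to the points of $A$, the set $\mc C$ is the part in $\C$ of the projection of these graphs.
\end{proof}

\section{WKB Exponents}\label{sec:wkb}

The growth rate of a sequence of holomorphic functions is always subharmonic. Flatness asks for more, since $w_W$ is a minimum of subharmonic functions, taken over the bases of $W$. The following theorem shows that this minimum is nevertheless subharmonic. In it, norms may take the value $-\infty$ on non-zero vectors, but a subharmonic function is never identically $-\infty$.

\begin{thm}\label{thm:det}
Let $V$ be a finite-dimensional space over a countable field. Let $w$ be a family of norms on $V$, parametrised by a plane domain, such that $w_v$ is subharmonic for all $v\ne0$. Then $w_W$ is subharmonic for every subspace $W$.
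\end{thm}

Suppose that the flag of sublevel sets jumps across a smooth Stokes line. The flags on the two sides have a common adapted basis, and then $w_V$ is the sum of the subharmonic functions $w_b$ over that basis. We show that, without any regularity, almost every point has two sides in a sense which suffices for this argument.

\subsection{The two sides of a point}
Let $\mc D$ be the space of differences of locally bounded subharmonic functions on a plane domain. It is closed under $\max$. Each $a\in\mc D$ is approximately continuous at every point $z$, and its means over the circles $\partial B_r$ centred at $z$ satisfy Jensen's formula
\begin{equation}\label{eq:jensen}
\operatorname{mean}_{\partial B_r}a-a(z)=\frac1{2\pi}\int_0^r\Delta a(B_t)\frac{dt}t .
\end{equation}
In particular, an element of $\mc D$ with $\Delta a\ge0$ is subharmonic.

We call lattice a countable subset $L\subset\mc D$ which is closed under $\max$ and under $\Q$-linear combinations. A finite measure $\nu$ dominates $L$ if $\Delta a\ll\nu$ for all $a\in L$. Such measures exist, and we write $\delta a=d(\Delta a)/d\nu$. A homomorphism is a $\Q$-linear map which commutes with $\max$. We order $\R^2$ lexicographically.

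\begin{lem}\label{lem:sides}
Let $\nu$ dominate a lattice $L$. For $\nu$-almost every $z$ there are homomorphisms $\iota_\pm:L\to\R^2$ of the form
\[
\iota_\pm(a)=\big(a(z),\tau_\pm(a)\big),\qquad\text{with}\quad\tau_+(a)+\tau_-(a)=\delta a(z).
\]
\end{lem}
\begin{proof}
By the Besicovitch differentiation theorem, $\nu$-almost every $z$ satisfies
\begin{equation}\label{eq:good}
\liminf_{r\to0}r^{-2}\nu(B_r)>0,\qquad|\Delta a-\delta a(z)\,\nu|(B_r)=o(\nu(B_r))\quad(a\in L).
\end{equation}
Fix such a point, abbreviate $\delta a(z)$ to $\delta a$, and let $L_0=\{a\in L:a(z)=0\}$.

We first construct homomorphisms $\tau_\pm:L_0\to\R$ with sum $\delta$, which vanish on $a$ whenever $\{a\ne0\}$ has Lebesgue density zero at $z$. If $\delta=0$ on $L_0$, we take $\tau_\pm=0$. Otherwise \eqref{eq:jensen} and \eqref{eq:good} show that $N(r)=\frac1{2\pi}\int_0^r\nu(B_t)\,dt/t$ is finite, and that
\begin{equation}\label{eq:means}
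\operatorname{mean}_{\partial B_r}a=(\delta a+o(1))N(r)\qquad(a\in L_0).
\end{equation}
Since $\liminf r^{-2}N(r)>0$, there are radii $r_k\to0$ with $N(r_k/2)\ge N(r_k)/8$.

For $a\in L_0$ put $a_k(\zeta)=a(z+r_k\zeta)/N(r_k)$, $|\zeta|<1$. By \eqref{eq:means} applied to $|a|$, these functions are bounded in $L^1$. Their Laplacians have bounded mass on each disc $|\zeta|<s<1$, because $\nu(B_{sr})\log\frac1s\le2\pi N(r)$. After passing to a diagonal subsequence, $a_k\to\tilde a$ in $L^1_{loc}$ for all $a\in L_0$. The map $a\mapsto\tilde a$ is a homomorphism. Let $T=\{\frac12<|\zeta|<\frac34\}$. By \eqref{eq:good}, \eqref{eq:means} and the choice of $r_k$, the following hold for $a,b\in L_0$:
\begin{enumerate}[label=(\alph*)]
\item $\int_T\tilde a=c\,\delta a$, with $c>0$ independent of $a$;
\item if $a\ge0$ and $\tilde a\ne0$, then $\delta a>0$;
\item $\delta b\cdot\tilde a-\delta a\cdot\tilde b$ is harmonic.
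\end{enumerate}
After discarding a null set of points $\zeta$, each evaluation $a\mapsto\tilde a(\zeta)$ is a homomorphism $L_0\to\R$, which vanishes on every $a$ such that $\tilde a=0$ almost everywhere.

We claim that, up to positive multiples, there are at most two non-zero evaluations. Suppose that $\phi_1,\phi_2,\phi_3$ are three inequivalent ones. They are non-negative on non-negative functions, so no two are proportional. The image of $(\phi_i,\phi_j)$ is then a dense $\Q$-subspace of $\R^2$. Choose $b_{ij}=-b_{ji}\in L_0$ with $\phi_i(b_{ij})>0>\phi_j(b_{ij})$, and put $u_i=\min_{j\ne i}b_{ij}^+$. Then $\tilde u_1,\tilde u_2,\tilde u_3$ are non-negative and non-zero, and at almost every point at most one of them is positive. By (b) and (c), the harmonic function $\delta u_2\cdot\tilde u_1-\delta u_1\cdot\tilde u_2$ is positive on $\{\tilde u_1>0\}$ and zero on $\{\tilde u_3>0\}$. Both sets have positive area, which is impossible.

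Let $T_\pm\subset T$ be the measurable sets, possibly empty, which correspond to the two classes of evaluations. Put $\tau_\pm(a)=c^{-1}\int_{T_\pm}\tilde a$. These maps are non-negative multiples of evaluations, so they are homomorphisms. Their sum is $\delta$ by (a). If $\{a\neq0\}$ has density zero at $z$, then $\tilde a=0$ and $\tau_\pm(a)=0$.

Now extend $\tau_+$ to $L$ in any $\Q$-linear way, and put $\tau_-=\delta-\tau_+$. It remains to check that $\iota_\pm(a^+)=\iota_\pm(a)^+$. If $a(z)=0$, this has been shown. If $a(z)<0$, approximate continuity shows that $\{a^+\ne0\}$ has density zero at $z$, so both sides vanish. If $a(z)>0$, use $a^+=a+(-a)^+$.
\end{proof}

\subsection{Sums of exponents}
\begin{proof}[Proof of Theorem \ref{thm:det}]
It suffices to treat $W=V$. Replacing $w_v$ by $\max\{w_v,-C\}$ for $v\ne0$ gives a family with exponents $\max\{\la_i,-C\}$. Their sum decreases to $w_V$ as $C\to\infty$. Also $w_V$ is finite outside the null set $\bigcup_{v\neq0}\{w_v=-\infty\}$. We may therefore assume that the $w_v$ are uniformly bounded below. They are locally uniformly bounded above by their maximum over a basis.

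Let a lattice $L$ contain all $w_v$, let $\nu$ dominate it, and choose $\iota_\pm$ at $\nu$-almost every point $z$. Then $w^\pm(v)=\iota_\pm(w_v)$ are two norms with values in $\R^2$. Their exponents $\la_i^\pm$ have first components $\la_i(z)$. We prove by induction on $d=\dim V$ that
\begin{enumerate}
\item $w_V$ is subharmonic;
\item if $L$ contains $w_W$ for all subspaces $W$, then $\iota_\pm(w_V)=w^\pm_V$ at $\nu$-almost every point.
\end{enumerate}
The case $d=1$ is trivial. Let $d\ge2$, and let $L$ be any lattice containing $w_W$ for all $W\ne V$. By induction and \ref{A4}, the functions $M_1,\dots,M_{d-1}$ are subharmonic and belong to $L$. For the same reason, $\la_k\in L$ and $\iota_\pm(\la_k)=\la_k^\pm$ for $k\ge2$, at $\nu$-almost every point.

For each line $\ell\subset V$ put $g_\ell=(\la_2-w_\ell)^+\in L$. For any norm, at most one line has value less than $\la_2$, and that value is $\la_1$. Hence
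\begin{equation}\label{eq:la1}
\la_1=\la_2-\sum_\ell g_\ell,\qquad\la_1^\pm=\la_2^\pm-\sum_\ell\iota_\pm(g_\ell),
\end{equation}
and at a given point each sum has at most one non-zero term.

We show that the Laplacian of the first sum can be taken term by term. If $w_\ell(z)>\la_2(z)$, then $\iota_\pm(g_\ell)=0$. Otherwise let $k$ be the largest index with $\la_k(z)=\la_2(z)$. Then $w_\ell^\pm\le\la_k^\pm$, and so
\[
\iota_\pm(g_\ell)=(\la_2^\pm-w_\ell^\pm)^+\le\la_k^\pm-w_\ell^\pm .
\]
The two sides have the same first component. Adding the second components over both signs, we get
\[
\delta g_\ell\le\delta\la_k-\delta w_\ell\le\delta M_{d-k+1}.
\]
At most two of the numbers $\delta g_\ell(z)$ are non-zero. Therefore
\begin{equation}\label{eq:sum}
\sum_\ell(\Delta g_\ell)^+\le\Delta p,\qquad p=2(M_1+\dots+M_{d-1}).
\end{equation}
It follows that $p-\sum_\ell g_\ell$ is a locally bounded decreasing limit of subharmonic functions. So $\sum_\ell g_\ell$ and $w_V$ belong to $\mc D$. For a test function $\varphi\ge0$, \eqref{eq:sum} also gives
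\[
\sum_\ell\int\varphi\,d(\Delta g_\ell)^-\le\int\varphi\,d(\Delta p)+\int|\Delta\varphi|\sum_\ell g_\ell<\infty .
\]
Hence $\sum_\ell\Delta g_\ell$ converges locally in total variation.

By \eqref{eq:la1}, we conclude that $\Delta w_V\ll\nu$, and that its density is the sum of the second components of $w_V^+$ and $w_V^-$. Let $B$ be a basis adapted to both $w^+$ and $w^-$; it depends on $z$. Then
\begin{equation}\label{eq:density}
\delta w_V(z)=\sum_{b\in B}\big(\tau_+(w_b)+\tau_-(w_b)\big)=\sum_{b\in B}\delta w_b(z)\ge0 .
\end{equation}
This proves (1).

For (2), suppose also that $w_V\in L$. The function $a=\sum_{b\in B}w_b-w_V$ is non-negative by \ref{A2}. It vanishes at $z$, since $B$ is adapted to $w(z)$. So $\tau_\pm(a)\ge0$. By \eqref{eq:density} their sum is zero, hence $\iota_\pm(a)=0$. This says that $\iota_\pm(w_V)=w_V^\pm$.
\end{proof}

\section{Root Asymptotics}\label{sec:proof}

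We now prove Theorem \ref{thm:asymp}, and with it the existence statement of Theorem \ref{thm:eq}. We use the following compactness theorem \cite[Theorem 4.1.9]{horm}. A sequence of subharmonic functions on a domain, locally uniformly bounded above, either tends to $-\infty$ locally uniformly, or has a subsequence which converges in $L^1_{loc}$ to a subharmonic function.

\begin{proof}[Proof of Theorem \ref{thm:asymp} and of existence in Theorem \ref{thm:eq}]
We start with type I, and normalise $Q$ provisionally by $\max_j\max_{|z|\le1}|Q_j|=1$. Then $|Q_j|\le\max\{1,|z|\}^{\deg Q_j}$, and all degrees are at most $n$.

For $v\in V$ choose a holomorphic function $g\not\equiv0$ on $\Om$ such that $gv$ is holomorphic, and apply the compactness theorem to $\frac1n\log|gQ\cdot v|$. Since $V$ is countable and $\frac1n\log|g|\to0$, every subsequence has a further subsequence along which
\[
\frac1n\log|Q\cdot v|\to u_v\qquad\text{for all }v\in V .
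\]
Here $u_v$ is subharmonic or identically $-\infty$. The relations
\[
u_{cv}=u_v\quad(c\in K\setminus\{0\}),\qquad u_{v+v'}\le\max\{u_v,u_{v'}\},\qquad u_{v\circ\gamma}=u_v\circ\gamma
\]
hold almost everywhere, and hence everywhere. The bounds on the $Q_j$ give $u_v\le\log^+|z|$ for all $v$, and $u_{e_j}\le\theta_j\log^+|z|$ for $j\ge1$. The maximum principle for $z^nQ\cdot F$ on $R\le|z|\le\infty$ gives $u_F\le-\log|z|+2\log R$ on $\mc E$. Thus
\begin{equation}\label{eq:ubound}
u_{v_j}\le\theta_j\log|z|+C\quad\text{on }\mc E\qquad(0\le j\le m).
\end{equation}

The set $V_0=\{v:u_v\equiv-\infty\}$ is a $\Gamma$-invariant subspace. It is proper, because $\max_j\max_{|z|=R}|Q_j|\ge1$. So $u$ induces a family of norms on $V/V_0$, to which Theorem \ref{thm:det} applies. Its sum of exponents $U$ is subharmonic and $\Gamma$-invariant. As a function on $\Omega$ it is bounded above near $A$, so it extends subharmonically to $\C$.

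By Lemma \ref{lem:span}, $F\notin V_0$. Hence $V/V_0$ has a basis consisting of $v_0$ and of the $v_j$ with $j$ in some set $J\subset\{1,\dots,m\}$. By \ref{A2} and \eqref{eq:ubound},
\[
U\le\Big(-1+\sum_{j\in J}\theta_j\Big)\log|z|+O(1)\qquad(z\to\infty).
\]
If $V_0\ne0$, the coefficient is negative, which contradicts the maximum principle. So $V_0=0$, and $U$ is bounded above, hence constant. By Theorem \ref{thm:det}, the family $u-U/d$ is flat. It is therefore an equilibrium norm. This proves existence, and by Step \ref{s3} the limit $u$ equals $w$ up to an additive constant.

To fix that constant, take a disc $B\Subset\Omega$ and rescale $Q$ so that
\[
\int_B\frac1n\log\max_j|Q_j|=\int_B\la_d .
\]
Since $\la_d=\max_jw_{e_j}$, every subsequence now has a further subsequence with limit $w$. So the whole sequence converges to $w$.

For type II, define $u$, $V_0$ and $U$ in the same way from $P$. The basis dual to $(v_j)$ is $\xi_0=e_0$ and $\xi_j=e_j-f_je_0$, $j\geq1$. Conditions \eqref{eq:II} give
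\[
u_{\xi_j}\le-\theta_j\log|z|+C\quad\text{on }\mc E\qquad(0\le j\le m).
\]
Suppose $V_0\ne0$. By Lemma \ref{lem:span} and $\Gamma$-invariance, $V_0$ is not contained in the hyperplane $F^\perp$, which is spanned by $\xi_1,\dots,\xi_m$. Some of these vectors therefore form a basis of $V/V_0\neq 0$. Then $U\to-\infty$ at infinity, which is impossible. So again $V_0=0$, the function $U$ is constant, and $u'=u-U/d$ is flat with $u'_V=0$.

The dual of $u'$ is flat by \ref{A1}. It satisfies (i) and (ii) of Definition \ref{def:eq}, the latter because its exponents are the opposites of those of $u'$. If $\xi\cdot v_j\ne0$, then \ref{A5} gives $u'_\xi\ge-\theta_j\log|z|-C'$ on $\mc E$, which is (iii). By uniqueness, $u'=w^*$. We fix the constant as before.
\end{proof}

\appendix
\section{Norms and Flags}

We record the facts on norms used above. Items \ref{A1}--\ref{A4} hold for norms with values in any totally ordered abelian group.

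\begin{enumerate}[label=(A\arabic*),itemsep=4pt]
\item\label{A1} The sublevel sets of a norm form a finite chain of subspaces. A basis is adapted exactly when each of them is spanned by a part of it. By the Bruhat decomposition, two chains of subspaces have a common basis of this kind. In a basis adapted to $w$ and $w'$, the number of vectors with $w\le s$ and $w'\le t$ is $\dim(\{w\le s\}\cap\{w'\le t\})$. So the exponents and the pairs of values are well defined.

The dual of an adapted basis is adapted to $w^*$, with the opposite values. Choosing an adapted basis which contains a basis of $W$, we obtain $w^*_{W^\perp}=w_W-w_V$.

\item\label{A2} We have $\la_i=\min_{\dim W=i}\max_{v\in W}w(v)$. Hence $\sum_iw(b_i)\ge w_V$ for every basis $(b_i)$.

\item\label{A3} Let $\dim W=k$. By counting dimensions, the $i$-th exponent of $w|_W$ lies between $\la_i$ and $\la_{d-k+i}$, so $s_k\le w_W\le M_k$. Suppose that $\la_k<\la_{k+1}$. If $W=\{w\le\la_k\}$, then $w_W=s_k$. Otherwise the largest exponent of $w|_W$ is at least $\la_{k+1}$, and $w_W-s_k\ge\la_{k+1}-\la_k$.

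\item\label{A4} Fix any basis of $V$. Then $M_k$ is the maximum of $w_W$ over the coordinate subspaces $W$ of dimension $k$. Indeed, one such $W$ is complementary to the span of the $d-k$ lowest vectors of an adapted basis. For this $W$, \ref{A2} gives $w_V\le s_{d-k}+w_W$, that is, $w_W\ge M_k$.

\item\label{A5} Let $w_V=0$, and let $(b_j)$ be a basis with $w(b_j)\le t_j+C$, where $\sum t_j=0$ and $C\ge0$. Then
\[
\Big|w\Big(\sum c_jb_j\Big)-\max_{c_j\ne0}t_j\Big|\le dC
\]
for every non-zero vector $v=\sum c_jb_j$. The upper bound is clear. For the lower bound, if $c_j\ne0$, replace $b_j$ by $v$ and apply \ref{A2}. By \ref{A2} again, the exponents are within $dC$ of the ordered $t_j$.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{akv} A. I. Aptekarev, A. B. J. Kuijlaars and W. Van Assche, Asymptotics of Hermite--Pad\'e rational approximants for two analytic functions with separated pairs of branch points (case of genus 0), \emph{Int. Math. Res. Pap.} (2008).
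\bibitem{bhp} S. J. Bernau, C. B. Huijsmans and B. de Pagter, Sums of lattice homomorphisms, \emph{Proc. Amer. Math. Soc.} 115 (1992).
\bibitem{chud} G. V. Chudnovsky, Pad\'e approximation and the Riemann monodromy problem, in \emph{Bifurcation Phenomena in Mathematical Physics and Related Topics}, Reidel, 1980.
\bibitem{efs} A. Eremenko, B. Fuglede and M. Sodin, On the Riesz charge of the lower envelope of $\delta$-subharmonic functions, \emph{Potential Anal.} 1 (1992).
\bibitem{es} A. Eremenko and M. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, \emph{St. Petersburg Math. J.} 3 (1992).
\bibitem{eg} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{gr} A. A. Gonchar and E. A. Rakhmanov, On the convergence of simultaneous Pad\'e approximants for systems of functions of Markov type, \emph{Trudy Mat. Inst. Steklov.} 157 (1981).
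\bibitem{grs} A. A. Gonchar, E. A. Rakhmanov and V. N. Sorokin, Hermite--Pad\'e approximants for systems of Markov-type functions, \emph{Sb. Math.} 188 (1997).
\bibitem{gs} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992).
\bibitem{horm} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{knps} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, \emph{Comm. Math. Phys.} 336 (2015).
\bibitem{kpsc} A. V. Komlov, R. V. Palvelev, S. P. Suetin and E. M. Chirka, Hermite--Pad\'e approximants for meromorphic functions on a compact Riemann surface, \emph{Russian Math. Surveys} 72 (2017).
\bibitem{mrs} A. Mart\'inez-Finkelshtein, E. A. Rakhmanov and S. P. Suetin, Asymptotics of type I Hermite--Pad\'e polynomials for semiclassical functions, \emph{Contemp. Math.} 661 (2016).
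\bibitem{maro} D. Masoero and P. Roffelsen, Roots of generalised Hermite polynomials when both parameters are large, \emph{Nonlinearity} 34 (2021); arXiv:1907.08552.
\bibitem{nuttall} J. Nuttall, Asymptotics of diagonal Hermite--Pad\'e polynomials, \emph{J. Approx. Theory} 42 (1984).
\bibitem{rakh} E. A. Rakhmanov, Zero distribution for Angelesco Hermite--Pad\'e polynomials, \emph{Russian Math. Surveys} 73 (2018).
\bibitem{rans} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
\bibitem{stahl} H. Stahl, The convergence of Pad\'e approximants to functions with branch points, \emph{J. Approx. Theory} 91 (1997).
\bibitem{tv} X. Tolsa and A. Volberg, On Tsirelson's theorem about triple points for harmonic measure, \emph{Int. Math. Res. Not.} (2018).
\end{thebibliography}

\end{document}
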